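# Delocalization of the Eigenvectors of Random Toeplitz Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the periodograms of the eigenvectors of a random symmetric Toeplitz matrix. Sen and Virág (2013) conjectured that, with high probability, every eigenvector has almost all of its mass on $n^{o(1)}$ frequencies. We disprove this for Gaussian entries. With probability bounded away from zero, a positive fraction of the eigenvectors keep a fixed share of their mass outside every set of $n^{c}$ frequencies. The proof compares tapered Fourier transforms on the left and on the right of the two ends of the observation window. We show that the sign of this comparison stays random over a polynomial range of bandwidths. By Jensen's formula, this forces a transfer matrix to grow polynomially.

## 1 Introduction

The spectral theory of random Toeplitz matrices has mostly concerned eigenvalues. Bryc, Dembo and Jiang (2006) and Hammond and Miller (2005) established the limiting spectral distribution, and Sen and Virág (2011) showed that it has a bounded density. The spectral norm has also been studied in detail [see, e.g., Meckes (2007), Sen and Virág (2013) and Onatski (2025)].

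For the eigenvectors there are two opposite predictions. In the frequency domain the matrix resembles a random diagonal matrix, and Sen and Virág (2013, Conjecture 2) proposed that all eigenvectors are localized there. On the other hand, frequencies at distance $r$ interact with strength of order $1/r$, which is the critical decay in the heuristic theory of Levitov (1990). Numerical and heuristic work by Bogomolny (2020) and Bogomolny and Giraud (2021) points to intermediate level statistics and fractal eigenvectors. We know of no earlier proof of either prediction for the bulk of the spectrum.

We show that the localization conjecture is false. The failure is polynomial in $n$ and involves a positive fraction of the eigenvectors. In particular, the mean entropy of their periodograms has order $\log n$.

Our construction resembles an idea of Casini and Perron (2021). They detect a break in a time-varying spectrum by comparing tapered Fourier transforms from the two sides of a date, and they use that comparisons at well-separated frequencies are asymptotically independent. A Toeplitz matrix is a stationary filter applied within a window, and the window has two breaks. We form a matrix-valued ratio of left and right transforms at these breaks and compare its values at separated frequencies. We borrow the viewpoint of breaks, but none of their theorems.

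Several other ingredients have known origins. The algebra is that of integrable operators [cf. Its, Izergin, Korepin and Slavnov (1990)]. Our eigenvalue count is modeled on the flux-insertion argument of Laughlin (1981). Subharmonicity was used to bound Lyapunov exponents by Herman (1983), and Deroin and Dujardin (2017) related such exponents to the degree of a holomorphic map. Spectral averaging is used as in Simon and Wolff (1986), and was applied to Toeplitz matrices by Sen and Virág (2011). Our contribution is the lower bound on growth across bandwidths and its consequence for eigenvectors.

Section 2 describes the ensemble and states the main theorem. Section 3 introduces the transforms and their local properties. Section 4 establishes growth across bandwidths, and Section 5 returns to the eigenvectors. Section 6 concludes. All proofs are in the supplement that follows the references.

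## 2 The Matrix Ensemble and the Localization Problem

Section 2.1 states the problem and its solution. Section 2.2 sets up the representation used in the proofs. The letters $c$ and $C$ denote positive constants that may change from line to line.

### 2.1 The Localization Problem

Let $T_n=(a_{|s-t|})_{0\le s,t<n}$, where the $a_k$ are i.i.d. $\mathscr N(0,1)$. Its spectrum is almost surely simple, because the discriminant is a polynomial in the $a_k$ that is nonzero in the tridiagonal case. Let $v_1,\dots,v_n$ be real unit eigenvectors, with periodograms
$$I_\alpha(k)=\frac1{2n}\Big|\sum_{t=0}^{n-1}v_\alpha(t)e^{-\pi ikt/n}\Big|^2,\qquad k=0,\dots,2n-1 .$$
Each $I_\alpha$ sums to one. These are the squared coordinates of the eigenvectors of the Fourier-domain matrix of Sen and Virág (2013), leaving aside its artificial kernel. Their conjecture asserts that, with probability tending to one, each $I_\alpha$ has mass $1-o(1)$ on some set of size $n^{o(1)}$.

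**Theorem 2.1.** *There are $c_*,\kappa>0$ such that, for all large $n$,*
$$\mathbb E\,\frac1n\sum_{\alpha=1}^n\sum_{k=0}^{2n-1}I_\alpha(k)\,\mathbf 1\{I_\alpha(k)\le n^{-\kappa}\}\ge c_* .\tag{2.1}$$
*Consequently, with probability at least $c_*/4$, at least $c_*n/4$ of the eigenvectors satisfy*
$$\max_{|S|\le n^{\kappa/2}}\ \sum_{k\in S}I_\alpha(k)\le 1-c_*/4 .$$

The sets $S$ are arbitrary and may depend on the eigenvector. By (2.1), the entropy $-\sum_kI_\alpha(k)\log I_\alpha(k)$, averaged over $\alpha$, has expectation at least $c_*\kappa\log n$. This matches the trivial upper bound $\log(2n)$ up to a constant factor.

### 2.2 Circulant Embedding

Fix a size $m$ and put $N=4m$. On $\mathbb C^{\mathbb Z_N}$, with standard basis $(e_t)$, let $Ze_t=e_{t+1}$ and let $P$ be the projection onto $e_0,\dots,e_{m-1}$. Define
$$\zeta_j=e^{2\pi ij/N},\qquad \delta_j=N^{-1/2}(\zeta_j^{-t})_t,\qquad p_j=P\delta_j ,$$
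so that $Z\delta_j=\zeta_j\delta_j$.

**Definition 2.1.** An *array of size $m$* is a family $(d_j)_{j\in\mathbb Z_N}$ of real random variables with $\mathbb Ed_j^2\le2$. It defines $D=\sum_jd_j\delta_j\delta_j^*$ and the Toeplitz matrix $H=PDP$, acting on the range of $P$.

(i) The array is *standard* if the $d_j$ are i.i.d. $\mathscr N(0,1)$.

(ii) It is *symmetric* if $d_{-j}=d_j$ and $d_0,\dots,d_{2m}$ are independent centered normals, with variance 2 for $j\in\{0,2m\}$ and variance 1 otherwise.

For a symmetric array of size $n$, $\sqrt N H$ has the law of $T_n$ with $a_0$ replaced by $\sqrt2a_0$. This replacement does not change the eigenvectors.

Throughout, $\lambda$ is uniform on $\Lambda=[0.01,0.02]$ and independent of all arrays. Both $\mathbb P$ and $\mathbb E$ include the average over $\lambda$. Bounds written $O_{\mathbb P}(1)$ are uniform over arrays, sizes and the deterministic points involved.

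## 3 Left and Right Transforms and Their Local Behavior

Section 3.1 defines the transforms and records exact identities. Section 3.2 presents their probabilistic properties.

### 3.1 The Transforms

The window has breaks at the dates $m$ and $0$. With $U=(e_m,e_0)$, $\sigma=\mathrm{diag}(1,-1)$ and $V=\sigma U^*Z$, this reads
$$ZP-PZ=UV .$$
Let $\Gamma_z=(z-Z)^{-1}$. Then
$$\Gamma_ze_t=-\sum_{k\ge0}z^ke_{t-1-k}\quad(|z|<1),\qquad \Gamma_ze_t=\sum_{k\ge0}z^{-k-1}e_{t+k}\quad(|z|>1).\tag{3.1}$$
These are exponentially tapered Fourier vectors to the left and to the right of $t$. Define
$$G=(\lambda-DP)^{-1}D,\qquad A=I+GP,$$
and the $2\times2$ matrices
$$Y(z)=I-VG\Gamma_zU,\qquad W(z,w)=Y(z)^{-1}Y(w),\qquad M(z)=\sigma W(1/\bar z,z).$$
Here $Y(\infty)=I$, and $M$ is defined for $|z|<1$. Thus $M$ is the ratio of the left transform to the right transform, and $W$ is a transfer matrix between two tapers.

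Square brackets indicate the coordinate $s=x+iy$, where $z=e^{2\pi is/N}$. For example, $M[s]=\sigma W[\bar s,s]$. We think of $x$ as a frequency and $|y|$ as a bandwidth. The point $z=0$ is $s=i\infty$.

**Lemma 3.1.** *The following hold for every array.*

*(i) $\det Y=1$ and $W(z,w)=I-(z-w)V\Gamma_zG\Gamma_wU$.*

*(ii) $M(z)=\sigma+(1-|z|^2)(\Gamma_zU)^*G\Gamma_zU$. This matrix is Hermitian with determinant $-1$, and $M(w)=W(z,w)^*M(z)W(z,w)$.*

*(iii) If $\widetilde Y$ comes from a second array $(\tilde d_j)$ of the same size, then $\widetilde YY^{-1}$ has poles only at those $\zeta_j$ with $\tilde d_j\ne d_j$.*

*(iv) The vectors $\varphi_j(z)=Y(z)^{-1}VA\delta_j$ satisfy*
$$\varphi_j(z)=(z-\zeta_j)V\Gamma_zA\delta_j,\qquad \varphi_l(z)^*M(z)\varphi_j(z)=\lambda(1-\bar\zeta_l\zeta_j)\,p_l^*(\lambda-H)^{-1}p_j .$$

*(v) Shifting the array and the arguments $s$ by one unit conjugates $W$ and $M$ by $\mathrm{diag}(i,1)$.*

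We often use that $\|W^{-1}\|=\|W\|\ge1$, which follows from $\det W=1$.

### 3.2 Tightness, Locality and the Sign of the Ratio

Write $\omega(y)=|y|^{-1/2}+|y|^{-1}$.

**Lemma 3.2.** *The following hold for every array and all $t>0$.*

*(i) For deterministic vectors $f$ and $g$, $\mathbb P(|f^*Gg|>t)\le C\|f\|\|g\|/t$.*

*(ii) If $s,s'$ have imaginary parts $y,y'$ with $0<|y|,|y'|\le N$, then*
$$\mathbb P(\|W[s,s']-I\|>t)\le\frac{C|s-s'|\,\omega(y)\omega(y')}t,\qquad \mathbb P(\|W[i\infty,s]-I\|>t)\le\frac{C\sqrt N\,\omega(y)}t .$$

*(iii) Let $R\to\infty$ and $R/N\to0$. The maps $\xi\mapsto W[x+iR,x+R\xi]$ and $\xi\mapsto M[x+R\xi]$ are tight for locally uniform convergence on $\mathrm{Im}\,\xi>0$. The reciprocals of $M_{11}[iR]$, $M_{22}[iR]$ and $M_{11}(0)$ are $O_{\mathbb P}(1)$.*

The next lemma bounds the influence of distant frequencies and of the size of the array.

**Lemma 3.3.** *(i) Suppose two arrays of the same size agree for $|j-x|\le L$, where $1\le L\le N/8$. Put $b=x+iL$. Then $\widetilde W[b,s]=\mathcal E(s)W[b,s]$, where $\mathcal E$ is holomorphic on $|s-x|<L$ and*
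$$\sup_{|s-x|\le L/2}\|\mathcal E(s)\|=O_{\mathbb P}(1).$$

*(ii) Suppose two arrays with sizes in $[n,2n]$ agree for $|j|\le L=KR$, where $K\ge4$, $R\to\infty$ and $L\le n^{1/100}$. Then*
$$\widetilde M[iR]-M[iR]=K^{-1}\|W[iL,iR]\|^2\,O_{\mathbb P}(1)+o_{\mathbb P}(1),$$
*where the $O_{\mathbb P}(1)$ is uniform in $K$.*

Hence the ratios at separated frequencies are nearly independent, provided $W$ grows slowly between bandwidths. The next result shows that they remain random when $\lambda$ is given.

**Proposition 3.1.** *Consider a standard array whose size is uniform on $\{n+1,\dots,2n\}$, and let $\log^5n\le R\le n^{1/200}$. With probability tending to one,*
$$1/6\le\mathbb P\big(M_{11}[iR]<0\mid\lambda\big)\le5/6 .$$

The sign records whether an eigenvalue above $\lambda$ is lost when one tapered Fourier vector is removed. After that removal, the ensemble is nearly a Toeplitz ensemble of size $m-1$. The probabilities therefore telescope in $m$, up to a controlled error.

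## 4 Growth Across Bandwidths

In this section the array is standard and of size $n$. Since $\det M(0)=-1$, we can measurably choose a unit row vector $e$ with $eM(0)^{-1}e^*=0$. Put $r(s)=eW[i\infty,s]$. By Lemma 3.1(ii), $r(s)M[s]^{-1}r(s)^*=0$ throughout the upper half-plane. Equivalently,
$$\mathfrak q(M,r):=M_{22}|r_1|^2+M_{11}|r_2|^2-2\,\mathrm{Re}(M_{12}r_1\bar r_2)=0 .\tag{4.1}$$
The function $u=\log\|r\|$ is subharmonic. Therefore
$$\ell(y)=\mathbb E\,\frac1N\int_0^Nu(x+iy)\,dx$$
is nonnegative and nonincreasing in $y$. Its increments control the whole transfer matrix.

**Lemma 4.1.** *If $K=2^j$ with $j\ge1$, $R\ge1$ and $KR\le N$, then*
$$\mathbb E\log\|W[iKR,iR]\|\le C\sqrt j+3\{\ell(R)-\ell(KR)\}.$$

**Theorem 4.1.** *There are an integer $K_0\ge2$ and $\eta>0$ such that, for all large $n$ and all integers $R\in[\log^5n,\,n^{1/200}]$,*
$$\ell(R/K_0)-\ell(K_0R)\ge\eta .$$
*In particular, $\ell(R_0)\ge c\log n$ for $R_0=\lceil\log^5n\rceil$.*

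If $\ell$ were nearly flat, the direction of $r$ would be nearly constant, and the ratios at separated frequencies would be nearly independent. All of them would solve (4.1) with the same $r$. This forces them to share one sign, which Proposition 3.1 excludes.

## 5 From Growth to Eigenvectors

We now return to the real symmetric ensemble.

**Proposition 5.1.** *For a symmetric array of size $n$, there are $c,\kappa>0$ such that, for all large $n$ and all integers $x$ with $n/2<x<3n/2-2$,*
$$\mathbb P\Big(\max_{j\in\{x,x+2\}}|e_0^*(\lambda-H)^{-1}p_j|\ge n^{2\kappa}N^{-1/2}\Big)\ge c .$$

Spectral averaging turns this into a statement about eigenvectors. On a set of positive spectral weight, $\sqrt N|v_\alpha(0)|$ exceeds the Fourier coefficient $|p_j^*v_\alpha|$ by a power of $n$. Since $\sum_\alpha v_\alpha(0)^2=1$, the first quantity is rarely large. Hence the second is small, which gives Theorem 2.1.

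## 6 Conclusions

The eigenvectors of a Gaussian Toeplitz matrix do not satisfy the localization conjecture of Sen and Virág. The obstruction comes from the ends of the observation window, and it accumulates over order $\log n$ dyadic bandwidths. The proof uses compactness and gives no numerical value for $\kappa$. It shows failure with probability bounded away from zero, which suffices to refute the conjecture. We do not prove that this probability tends to one, and we do not treat non-Gaussian entries.

---

# Supplemental Material

Section S.A collects facts about resolvents and sampling. Section S.B proves the results of the paper in their logical order.

## S.A Results About Resolvents and Sampling

Boole's identity [see Loomis (1946)] states that, for weights $w_\alpha\ge0$ and real $\lambda_\alpha$, the set of real $\lambda$ with $|\sum_\alpha w_\alpha/(\lambda-\lambda_\alpha)|>t$ has measure $2\sum_\alpha w_\alpha/t$. Splitting complex weights into four nonnegative parts gives, for every Hermitian matrix $B$,
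$$\mathrm{Leb}\{\lambda:|f^*(\lambda-B)^{-1}g|>t\}\le C\|f\|\|g\|/t .\tag{S.1}$$

**Lemma S.A.1.** *Let $Q$ be a deterministic orthogonal projection. Let $f,g$ be deterministic vectors in its range, of norm at most one, with $|f^*g|\ge c_0>0$. For any array, the reciprocal of $h(\lambda)=f^*(\lambda-QDQ)^{-1}g$ is $O_{\mathbb P}(1)$.*

*Proof.* Since $\mathbb E\|Dg\|^2\le2$, we may work on the event $\|Dg\|\le T$ for a large constant $T$. We have $|h(iy)-f^*g/(iy)|\le T/y^2$. Taking $y=2T/c_0$ gives $|h(iy)|\ge c_0/(2y)$.

The rational function $h$ has no poles in the upper half-plane. Hence $\log|h(iy)|$ is at most the Poisson integral of $\log|h|$ over the real line. By (S.1), $\int\log^+|h|\,d\lambda\le C$. The Poisson density is bounded below on $\Lambda$, so $\int_\Lambda\log^-|h|\,d\lambda\le C(T,c_0)$. Markov's inequality completes the proof. $\square$

**Lemma S.A.2** (spectral averaging). *Let $B_t=B_0+tbb^*$ be Hermitian, with $b\neq0$, and let $h_t(\lambda)=b^*(\lambda-B_t)^{-1}b$. The rational functions*
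$$\tau(\lambda)=t+1/h_t(\lambda),\qquad\psi(\lambda)=(\lambda-B_t)^{-1}b/h_t(\lambda)$$
*do not depend on $t$. If $(\lambda_\alpha,v_\alpha)$ is a simple eigenpair of $B_t$ with $b^*v_\alpha\ne0$, then $\psi(\lambda_\alpha)=v_\alpha/(b^*v_\alpha)$. If $t$ has density $\varrho$, then for measurable $\chi\ge0$,*
$$\mathbb E_t\sum_\alpha|b^*v_\alpha|^2\chi(\lambda_\alpha)=\int\chi(\lambda)\varrho(\tau(\lambda))\,d\lambda .$$

*Proof.* The first claim follows from $(\lambda-B_t)^{-1}b=(\lambda-B_0)^{-1}b/(1-th_0)$. The second follows by comparing residues. For the third, the poles of $h_t=1/(\tau-t)$ are the solutions of $\tau(\lambda)=t$. Their residues $1/\tau'(\lambda)>0$ are the spectral weights of $b$. Now substitute $t=\tau(\lambda)$. $\square$

Let $\mathbb W$ be real white noise on the unit circle, with control measure $d\theta/2\pi$. For a finite Blaschke product $\Theta$, let $\mathcal K_\Theta$ be the orthogonal complement of $\Theta\mathsf H^2$ in the Hardy space $\mathsf H^2$. The formula of Clark (1972) states that
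$$\int f\bar g\,\frac{d\theta}{2\pi}=\sum_{\Theta(\zeta)=1}\frac{f(\zeta)\overline{g(\zeta)}}{|\Theta'(\zeta)|},\qquad f,g\in\mathcal K_\Theta .$$

**Lemma S.A.3.** *Let $\Theta$ have degree $k$, and write $\Theta(e^{i\theta})=e^{i\vartheta(\theta)}$ with $\vartheta(0)=0$. For $-k<j\le k$, define $\theta_j$ by $\vartheta(\theta_j)=\pi j$, and put $\vartheta_j'=\vartheta'(\theta_j)$. Let*
$$P^\Theta_{jj}=\frac12,\qquad P^\Theta_{jl}=\frac{\sin(\pi(j-l)/2)}{2\sqrt{\vartheta_j'\vartheta_l'}\,\sin((\theta_j-\theta_l)/2)} .$$
*Then $P^\Theta$ is an orthogonal projection. The nonzero eigenvalues of the form $f\mapsto\int|f|^2d\mathbb W$ on $\mathcal K_\Theta$ have the law of those of*
$$P^\Theta\,\mathrm{diag}\big(\sqrt{2\vartheta_j'}\,g_j\big)\,P^\Theta,\qquad g_j\ \text{i.i.d.}\ \mathscr N(0,1).$$

*Proof.* For $f,g\in\mathcal K_\Theta$, both $\Theta f\bar g$ and $\Theta\bar fg$ lie in $\zeta\mathsf H^2$. Hence $\Theta f\bar g\in\mathcal K_{\Theta^2}$. Clark's formula for $\Theta^2$ then shows that the Gaussian forms
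$$\int|f|^2d\mathbb W\qquad\text{and}\qquad\sum_jg_j(2\vartheta_j')^{-1/2}|f(e^{i\theta_j})|^2$$
have the same covariances. It also shows that $f\mapsto(f(e^{i\theta_j})/\sqrt{2\vartheta'_j})_j$ is an isometry on $\mathcal K_\Theta$.

The projection onto the range of this isometry is obtained by sampling the reproducing kernel $(1-\Theta(\zeta)\overline{\Theta(\zeta')})/(1-\zeta\bar\zeta')$. It equals $P^\Theta$ up to conjugation by a diagonal unitary matrix. $\square$

## S.B Mathematical Appendix

### S.B.1 Proofs of the Results of Section 3

#### Proof of Lemma 3.1

We have
$$G=\lambda^{-1}D+\lambda^{-1}DP(\lambda-H)^{-1}PD,\tag{S.2}$$
so $G$ is Hermitian. Also $A=\lambda(\lambda-DP)^{-1}$, $\lambda G=AD=DA^*$ and $PA=\lambda(\lambda-H)^{-1}P$. Since $D$ commutes with $Z$,
$$[Z,G]=GUVG,\qquad[Z,A]=GUVA .$$

(i) From $[Z,G]=-(z-Z)G+G(w-Z)+(z-w)G$ we obtain
$$(I+V\Gamma_zGU)(I-VG\Gamma_wU)=I-(z-w)V\Gamma_zG\Gamma_wU .$$
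Taking $w=z$ gives $Y(z)^{-1}=I+V\Gamma_zGU$, and the formula for $W$ follows. Next, $\Gamma_zUV=-P+\Gamma_zP(z-Z)$. Hence
$$\det Y(z)=\det(I-G\Gamma_zUV)=\det\{(\lambda-DP)^{-1}\Gamma_z(\lambda-DP)(z-Z)\}=1 .$$

(ii) Since $Z\Gamma_{1/\bar w}=-\bar w\Gamma_w^*$, part (i) gives
$$B(w,z):=\sigma W(1/\bar w,z)=\sigma+(1-\bar wz)(\Gamma_wU)^*G\Gamma_zU=B(z,w)^* .$$
This yields the formula for $M$. It also yields
$$M(w)=B(z,w)^*W(z,w)=\{M(z)W(z,w)\}^*W(z,w).$$

(iii) Using $\Gamma_zUV\Gamma_z=\Gamma_zP-P\Gamma_z$, we find
$$\widetilde Y(z)Y(z)^{-1}=I+V(\widetilde A\Gamma_zG-\widetilde G\Gamma_zA^*)U=I+\lambda^{-1}V\widetilde A\,\Gamma_z(D-\widetilde D)A^*U .$$

(iv) The first identity follows from
$$Y(z)^{-1}VA=V(A+\Gamma_z[Z,A])=V\Gamma_zA(z-Z).$$
In particular, $\varphi_l(0)=\zeta_l\sigma U^*A\delta_l$. By (ii), $\varphi_l^*M\varphi_j$ does not depend on $z$. At $z=0$ we have $M(0)=\sigma Y(0)$, so it equals
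$$\bar\zeta_l\,\delta_l^*A^*UVA\delta_j=\bar\zeta_l\,\delta_l^*[Z,PA]\delta_j=(1-\bar\zeta_l\zeta_j)\,\delta_l^*PA\delta_j .$$

(v) Let $\Omega=\mathrm{diag}(\zeta_1^{-t})$, so that $\Omega\delta_j=\delta_{j+1}$. The shifted array has $\Omega G\Omega^*$ in place of $G$. Substitute $\Omega^*Z\Omega=\zeta_1Z$ and $\Omega^*U=U\,\mathrm{diag}(i,1)$ in (i) and (ii). $\square$

#### Proof of Lemma 3.2

(i) Apply (S.1) to (S.2) conditionally on the array, and use $\mathbb E\|Df\|^2\le2\|f\|^2$.

(ii) For $|y|\le N$, both $\|\Gamma_zU\|^2$ and $\|V\Gamma_z\|^2$ are at most
$$\frac2N\sum_j|z-\zeta_j|^{-2}\le CN\omega(y)^2 .$$
The points $z,w$ corresponding to $s,s'$ satisfy $|z-w|\le C|s-s'|/N$. Also $\|V\Gamma_0\|=1$. Now combine (i) with Lemma 3.1(i).

(iii) By (ii), $\mathbb E\|W[x+iR,x+R\xi]\|^{1/2}$ is locally bounded in $\xi$. The function $\|W\|^{1/2}$ is subharmonic in $\xi$, so its local suprema have bounded expectation. Montel's theorem gives tightness. Tightness of $M$ follows from Lemma 3.1(ii) and $M[x+iR]=\sigma W[x-iR,x+iR]=O_{\mathbb P}(1)$.

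By (3.1), the two columns of $(1-|z|^2)^{1/2}\Gamma_zU$ are within $O(|z|^m)$ of unit vectors $f$ and $g$ with $Pf=f$ and $Pg=0$. Here $f$ is proportional to $\sum_{k<m}z^ke_{m-1-k}$. At $s=iR$ we have $|z|^m=e^{-\pi R/2}$. Put $Q=P+gg^*$. Part (i), (S.2) and the Schur complement formula give
$$M_{11}=\lambda f^*(\lambda-H)^{-1}f+o_{\mathbb P}(1),\qquad M_{22}=-\frac1{\lambda\,g^*(\lambda-QDQ)^{-1}g}+o_{\mathbb P}(1).\tag{S.3}$$
At $z=0$ there is no error term. Apply Lemma S.A.1 to the first expression and (S.1) to the second. $\square$

#### Proof of Lemma 3.3

(i) The function $\mathcal E(s)=\widetilde W[b,s]W[b,s]^{-1}$ is holomorphic on the disc by Lemma 3.1(iii). On that disc, Lemma 3.2(ii) and the Cauchy–Schwarz inequality give
$$\mathbb E\|\mathcal E(s)\|^{1/4}\le C(L/|\mathrm{Im}\,s|)^{1/2}.$$
The right-hand side has bounded area average. The claim follows from the subharmonicity of $\|\mathcal E\|^{1/4}$.

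(ii) Suppose first that the sizes are equal. Take $b=iL$ and $s=iR$. By (i) and Cauchy's estimate, $\mathcal E(\bar s)^{-1}\mathcal E(s)=I+O_{\mathbb P}(1/K)$. Moreover,
$$\widetilde W[\bar s,s]=W[b,\bar s]^{-1}\,\mathcal E(\bar s)^{-1}\mathcal E(s)\,W[b,s],$$
and $\|W[b,\bar s]\|\le\|W[b,s]\|\,\|W[s,\bar s]\|=O_{\mathbb P}(1)\|W[b,s]\|$. This proves the claim for equal sizes. Part (i) also gives $\|\widetilde W[b,s]\|=O_{\mathbb P}(1)\|W[b,s]\|$.

For different sizes, we pass through the two arrays obtained by setting $d_j=0$ for $|j|>L$. By the preceding paragraph, it suffices to show that their matrices $W[s,s']$ differ by $o_{\mathbb P}(1)$ for $s,s'\in\{iL,\pm iR\}$.

In the basis $(\delta_j)$, the matrix $G$ of a truncated array is supported on $|j|,|l|\le L$ and involves only the corresponding block of $P$. On this block, with $z,w$ corresponding to $s,s'$,
$$\delta_j^*P\delta_l=\int_0^{1/4}e^{2\pi i(j-l)t}dt+O(L/n),$$
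$$\delta_l^*U=N^{-1/2}(i^l,1),\qquad V\delta_j=N^{-1/2}\zeta_j\,(i^{-j},-1)^{\top},$$
$$\frac{\zeta_j(z-w)}{N(z-\zeta_j)(w-\zeta_l)}=\frac{s-s'}{2\pi i\,(s-j)(s'-l)}\,\{1+O(L/n)\}.$$
Thus the leading terms in Lemma 3.1(i) do not depend on the size. Applying Lemma 3.2(i) to each entry gives $\|G\|,\|\widetilde G\|\le CL^4$ with probability $1-O(1/L)$. Since $G-\widetilde G=G(P-\widetilde P)\widetilde G$ on the block, the two matrices $W$ then differ by $O(L^{13}/n)=o(1)$. $\square$

#### Proof of Proposition 3.1

Fix $m\in(n,2n]$. All estimates below are uniform in $m$. Let $\mathcal N(B)$ count the eigenvalues of $B$ above $\lambda$. Put $\mathcal N_m(\lambda)=\mathbb E(\mathcal N(H)\mid\lambda)$ for a standard array of size $m$. We use Lidskii's inequality in the form
$$\int|\mathcal N(B)-\mathcal N(B')|\,d\lambda\le\|B-B'\|_1,\tag{S.4}$$
where $\|\cdot\|_1$ is the trace norm. We write $\approx$ for equality up to an error that tends to zero in $L^1(\Lambda)$.

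*Step 1: the sign as a count.* Let $z=e^{-2\pi R/N}$, so that $z^m\le m^{-20}$ for large $n$. Let $H'$ be the compression of $H$ to the orthogonal complement of the vector $f$ in (S.3). Then
$$f^*(\lambda-H)^{-1}f=\det(\lambda-H')/\det(\lambda-H).$$
By interlacing, $\mathcal N(H)-\mathcal N(H')\in\{0,1\}$, and the ratio is negative exactly when this difference is one. Hence, by (S.3) and Lemma S.A.1,
$$\mathbb P(M_{11}[iR]<0\mid\lambda)\approx\mathcal N_m(\lambda)-\mathbb E(\mathcal N(H')\mid\lambda).\tag{S.5}$$

*Step 2: resampling.* Identify a vector $v$ with the polynomial $\sum_tv_t\zeta^t$. Comparing covariances shows that $H$ has the law of the form $(4m)^{-1/2}\int|v|^2d\mathbb W$ on polynomials of degree less than $m$. This law is invariant under reversal of the coordinates. We may therefore take $H'$ to be the restriction to polynomials vanishing at $z$.

Put
$$b_z(\zeta)=\frac{\zeta-z}{1-z\zeta},\qquad\Theta(\zeta)=\frac{\zeta^m-z^m}{(1-z^m\zeta^m)\,b_z(\zeta)} .$$
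Then $\Theta$ is a Blaschke product of degree $k=m-1$. Division by $b_z(\zeta)(1-z^m\zeta^m)$ maps the polynomials vanishing at $z$ onto $\mathcal K_\Theta$. It multiplies $|v|^2$ by $1+O(m^{-20})$ on the circle, which is negligible in (S.4). Lemma S.A.3 now gives
$$\mathbb E(\mathcal N(H')\mid\lambda)\approx\mathbb E(\mathcal N(P^\Theta SP^\Theta)\mid\lambda),\qquad S=\mathrm{diag}\Big(g_j\sqrt{\vartheta_j'/(2m)}\Big).$$
Here $\vartheta'=m-\mathcal P_z+O(m^{-15})$, where $\mathcal P_z(\theta)=(1-z^2)/|e^{i\theta}-z|^2$. The same error bound holds after one differentiation.

*Step 3: comparing projections.* Let $P^0$ be the projection of Lemma S.A.3 for the Blaschke product $\zeta^k$. We claim that
$$\|P^\Theta-P^0\|_1\le CR^{-1/2}\log m .\tag{S.6}$$
Put $\varepsilon=\vartheta'/k-1$ and $a(\theta)=R+m|\theta|$ for $|\theta|\le\pi$. Since $1-z\asymp R/m$,
$$|\varepsilon|\le C/a,\qquad|\varepsilon'|\le Cm/a^2,\qquad\int|\varepsilon|\,d\theta\le C/m .$$
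Write $\varepsilon_j=\varepsilon(\theta_j)$ and $a_j=R+|j|\asymp a(\theta_j)$.

For $j\ne l$, let $h$ be the cyclic distance between $j$ and $l$. Let $\gamma\asymp h/m$ be the length of the shorter arc from $\theta_j$ to $\theta_l$, and let $\bar\varepsilon$ be the mean of $\varepsilon$ on that arc. Then $|P^0_{jl}|\le C/h$, $|\bar\varepsilon|\le C/h$ and $P^\Theta_{jl}=\rho_{jl}P^0_{jl}$, where
$$\rho_{jl}=\frac{\sin(\gamma(1+\bar\varepsilon)/2)}{\sqrt{(1+\varepsilon_j)(1+\varepsilon_l)}\,\sin(\gamma/2)}=1+O\big(|\bar\varepsilon-\varepsilon_j|+|\bar\varepsilon-\varepsilon_l|+\gamma^2|\bar\varepsilon|\big).$$
Consequently,
$$|P^\Theta_{jl}-P^0_{jl}|\le\begin{cases}Ca_j^{-2},&h\le a_j/2,\\ C(a_j^{-1}+a_l^{-1})/h,&h>a_j/2 .\end{cases}$$
Since $\sum_la_l^{-2}\le C/R$, row $j$ has Euclidean norm at most $CR^{-1/2}/a_j$. The trace norm is at most the sum of the row norms, which proves (S.6).

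Since $\mathbb E\|S\|\le C\sqrt{\log m}$ and $R\ge\log^5n$, (S.4) allows us to replace $P^\Theta$ by $P^0$.

*Step 4: comparing variances.* By Lemma S.A.3, replacing $S$ by $\mathrm{diag}(g_j/\sqrt2)$ turns the expected count into $\mathcal N_{m-1}(\lambda)$. We change the standard deviations one at a time.

Given the other entries of $S$, the count is nondecreasing in the $j$th entry and has total increase at most one, because the perturbation has rank one. If that entry is $sg_j$, the expected count is a constant plus $\mathbb P(sg_j>\tau)$, for some $\tau\in[-\infty,\infty]$. Its derivative in $\log s$ has modulus at most
$$\sup_t|t|e^{-t^2/2}/\sqrt{2\pi}<0.242 .$$
The total change in the logarithms of the standard deviations is
$$\frac12\sum_j|\log(\va_j/m)|\Big|_{\va_j=\vartheta_j'}=\frac{1+o(1)}{2m}\sum_j\mathcal P_z(\theta_j)+o(1)=1+o(1).$$
Indeed, the $\theta_j$ have spacing $(1+o(1))\pi/m$, the kernel $\mathcal P_z$ varies on the larger scale $R/m$, and $\int\mathcal P_z\,d\theta=2\pi$. Hence, up to an error tending to zero in $L^1(\Lambda)$, (S.5) lies within $0.242$ of $\mathcal N_m(\lambda)-\mathcal N_{m-1}(\l)\big|_{\l=\lambda}$.

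*Step 5: averaging over $m$.* We have $\sum_j|p_j^*v|^2=1$ for unit vectors $v$ in the range of $P$. By Lemma S.A.2, the mean eigenvalue density of $H$ is therefore at most $4m/\sqrt{2\pi}\le1.6m$. Since $H$ and $-H$ have the same law,
$$m/2-1.6m\lambda\le\mathcal N_m(\lambda)\le m/2 .$$
The average of $\mathcal N_m-\mathcal N_{m-1}$ over $n<m\le2n$ equals $(\mathcal N_{2n}-\mathcal N_n)/n$, which lies in $[0.436,0.532]$ on $\Lambda$. Enlarging this interval by $0.242$ on each side keeps it strictly inside $[1/6,5/6]$. $\square$

### S.B.2 Proofs of the Results of Section 4

#### Proof of Lemma 4.1

Let $y_k=KR2^{-k}$ for $0\le k\le j$, and let $x_0$ be uniform on $[0,N)$. Let the increments $x_k-x_{k-1}$ be independent Cauchy variables of scale $y_k$. All of these are independent of $\lambda$ and the array. Put $s_k=x_k+iy_k$ and $W_k=W[s_{k-1},s_k]$. Each $x_k$ is uniform modulo $N$. By Lemma 3.2(ii),
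$$\mathbb E\|W_k\|^{1/2}\le C,\qquad\text{and hence}\qquad\mathbb E\log^2\|W_k\|\le C .$$

The conditional law of $s_k$ is the harmonic measure of the line $\mathrm{Im}\,s=y_k$ seen from $s_{k-1}$. Thus, given $\lambda$ and the array, $u(s_k)$ is a submartingale. Its increments have modulus at most $\log\|W_k\|$. In its Doob decomposition, the increasing part has terminal mean $\ell(R)-\ell(KR)$. Doob's inequality for the martingale part gives, for $\mu=\max_k|u(s_k)-u(s_0)|$,
$$\mathbb E\mu\le C\sqrt j+\ell(R)-\ell(KR).\tag{S.7}$$

Let $r_k=r(s_k)/\|r(s_0)\|$. Complete $r_0$ to a unitary matrix of determinant one by a row $r_0'$, and put $r_k'=r_0'W[s_0,s_k]$. Since $\det(r_k;r_k')=1$, we can write
$$r_k'=t_kr_k+w_k,\qquad w_k\perp r_k,\qquad\|w_k\|=1/\|r_k\|,\qquad t_0=0 .$$
From $r_k'=t_{k-1}r_k+w_{k-1}W_k$ we get $|t_k-t_{k-1}|\le e^{2\mu}\|W_k\|$. Hence
$$\|W[s_0,s_j]\|\le\|r_j\|+\|r_j'\|\le e^{3\mu}\Big(2+\sum_{k=1}^j\|W_k\|\Big).$$
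The logarithm of the last factor has mean at most $C\log(j+1)$.

Finally, move $s_0$ and $s_j$ horizontally to the real part $\lfloor x_j\rfloor$. By Lemma 3.2(ii), this changes $\mathbb E\log\|W\|$ by at most a constant. Lemma 3.1(v) and (S.7) complete the proof. $\square$

#### Proof of Theorem 4.1

Suppose the first assertion is false. Since $\ell$ is monotone, there is then a sequence $n\to\infty$, with integers $R=R_n$ in the stated range, such that
$$\ell(R/K)-\ell(KR)\to0\qquad\text{for every fixed }K\geq1.\tag{S.8}$$

*Step 1: a common direction.* Integrating the Laplacian of $u$ over a period gives
$$-\ell'(y)=\frac1N\,\mathbb E\iint_{[0,N]\times[y,\infty)}\Delta u,\qquad\Delta u=\frac{2\,|r_1\partial_sr_2-r_2\partial_sr_1|^2}{\|r\|^4}.$$
In particular, $\ell$ is convex. Averaging over integers $x$, we find one for which
$$\mathbb E\iint_{[x,x+R]\times[R/2,R]}\Delta u\le-R\,\ell'(R/2)\le4\{\ell(R/4)-\ell(R/2)\}\to0 .$$

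By Lemma 3.2(iii), the maps $\xi\mapsto r(x+R\xi)/\|r(x+iR)\|$ are tight. Their subsequential limits are holomorphic, and they never vanish because $\det W=1$. The Wronskian of a limit vanishes on a rectangle, so its direction is constant on the whole half-plane.

By Lemma 3.1(v), we may recenter at $x$. From (4.1) and the tightness of $M$ we conclude that, for every fixed $T$,
$$\min_{\|\rho\|=1}\ \max_{|t|\le T}\big|\mathfrak q(M[tR+iR],\rho)\big|\to0\quad\text{in probability}.\tag{S.9}$$

*Step 2: independent copies.* Let $\nu_n=\nu_n(\lambda)$ be the conditional law, given $\lambda$, of $M[iR]$ for the array of random size in Proposition 3.1.

Fix $q\ge2$ and $K=2^j\ge4$, and put $s_a=4aKR+iR$ for $a=1,\dots,q$. For each $a$, form a standard array with an independent random size. On $|l|\le KR$, let its $l$th entry be $d_{4aKR+l}$. Draw its other entries afresh. Let $M^{(a)}$ be the ratio of this array at $iR$.

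The $q$ windows are disjoint. Hence, given $\lambda$, the $M^{(a)}$ are i.i.d. with law $\nu_n$, whatever the value of $K$.

By Lemma 4.1 and (S.8), $\limsup_n\mathbb E\log\|W[iKR,iR]\|\le C\sqrt j$. Thus $K^{-1}\|W[iKR,iR]\|^2\to0$ in probability, as $n\to\infty$ and then $K\to\infty$. Shifts by multiples of four act trivially in Lemma 3.1(v). Lemma 3.3(ii) therefore gives, for every $\epsilon>0$,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\max_{a\le q}\|M[s_a]-M^{(a)}\|>\epsilon\Big)=0 .\tag{S.10}$$

*Step 3: the limiting law.* The random measures $\nu_n$ are tight by Lemma 3.2(iii). Along a subsequence, they converge in law to a random probability measure $\nu$ on the Hermitian matrices of determinant $-1$. Almost surely:

- **(a)** $\nu(M_{11}M_{22}=0)=0$, by Lemma 3.2(iii).
- **(b)** $\nu$ is invariant under $M_{12}\mapsto iM_{12}$. This follows from Lemma 3.1(v), because $M[1+iR]-M[iR]\to0$ in probability by Lemma 3.2(iii).

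The function
$$\mathcal Q_q(M^{(1)},\dots,M^{(q)})=\min_{\|\rho\|=1}\max_{a\le q}|\mathfrak q(M^{(a)},\rho)|$$
is continuous. The joint law of the $M^{(a)}$ does not depend on $K$. So (S.9) and (S.10) show that $\mathcal Q_q\to0$ in probability.

Hence, almost surely and for every $q$, $\mathcal Q_q$ vanishes on $(\operatorname{supp}\nu)^q$. By compactness of the unit sphere, a single unit row $\rho$ then satisfies
$$\mathfrak q(M,\rho)=0\qquad\text{for all }M\in\operatorname{supp}\nu .$$
Property (a) implies $\rho_1\rho_2\ne0$. By (b), $\mathrm{Re}(i^kM_{12}\rho_1\bar\rho_2)$ does not depend on $k$. It follows that $M_{12}=0$ on the support of $\nu$.

*Step 4: the contradiction.* By Step 3, (S.10) and Lemma 3.1(v), $M_{12}[iR]\to0$ in probability for the array of size $n$. Stationarity under integer shifts and Lemma 3.2(iii) strengthen this to
$$\max_{|t|\le T}|M_{12}[tR+iR]|\to0\quad\text{in probability, for every }T.$$
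Since $M_{11}M_{22}=|M_{12}|^2-1$, the continuous real function $M_{11}$ has no zero on this segment, with probability tending to one. Thus, for every fixed $K$, the numbers $M_{11}[s_1]$ and $M_{11}[s_2]$ have the same sign with probability tending to one.

By Proposition 3.1 and conditional independence, $M^{(1)}_{11}$ and $M^{(2)}_{11}$ have opposite signs with probability at least $5/18-o(1)$. Their reciprocals are tight. For large $K$, this contradicts (S.10), and the first assertion is proved.

For the second assertion, add the first over $R=R_0K_0^{2a+1}\le n^{1/200}$, $a\ge0$. There are at least $c\log n$ such terms, the sum telescopes, and $\ell\ge0$. $\square$

### S.B.3 Proofs of Proposition 5.1 and Theorem 2.1

#### Proof of Proposition 5.1

Let $s=x+iR_0$, and let $z$ be the corresponding point of the disc. Consider first a standard array. We have $u\le\log\|W[i\infty,\cdot]\|$. Theorem 4.1, Lemma 3.1(v) and Lemma 3.2(ii) therefore give
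$$\mathbb E\log\|W(0,z)\|\ge c\log n,\qquad\mathbb E\log^2\|W(0,z)\|\le C\log^2n .$$
By the Paley–Zygmund inequality, there is $\kappa>0$ such that $\|W(0,z)\|\ge n^{4\kappa}$ with probability bounded away from zero.

Couple the standard and symmetric arrays so that they agree for $1\le j<2n$. Apply Lemma 3.3(i) with $L=N/8$, and note that $W[i\infty,x+iL]=O_{\mathbb P}(1)$ for both arrays. For the symmetric array we obtain
$$\mathbb P(\|W(0,z)\|\ge n^{3\kappa})\ge c .\tag{S.11}$$

We now work with the symmetric array. Let $\Phi(z)$ be the matrix with columns $\varphi_x(z)$ and $\varphi_{x+2}(z)$. Recall that $A=I+GP$. Lemma 3.1(iv) and Lemma 3.2(i) give
$$\|\Phi(z)\|=O_{\mathbb P}(\sqrt{R_0/N}).$$
By Lemma 3.1(iv), the Hermitian matrix $\Phi^*M\Phi$ has zero diagonal. Since $\det M=-1$,
$$|\det\Phi(z)|=\lambda\,|1-\zeta_2|\,|p_{x+2}^*(\lambda-H)^{-1}p_x| .$$
We have $|p_{x+2}^*p_x|\to1/(2\pi)$. Hence Lemma S.A.1 gives $1/|\det\Phi(z)|=O_{\mathbb P}(N)$. Since $W(0,z)=\Phi(0)\Phi(z)^{-1}$, it follows that
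$$\|W(0,z)\|\le O_{\mathbb P}(\sqrt{R_0N})\,\|\Phi(0)\| .\tag{S.12}$$

Write $\varphi_j(0)=(\beta_1,\beta_2)^\top$. The relation $\varphi_j(0)^*M(0)\varphi_j(0)=0$ implies
$$|M_{11}(0)\beta_1+M_{12}(0)\beta_2|=|\beta_2| .$$
Both $M(0)$ and $1/M_{11}(0)$ are $O_{\mathbb P}(1)$ by Lemma 3.2. So $\|\varphi_j(0)\|=O_{\mathbb P}(1)|\beta_2|$. Finally,
$$|\beta_2|=|e_0^*A\delta_j|=\lambda\,|e_0^*(\lambda-H)^{-1}p_j| .$$
Combining this with (S.11) and (S.12) proves the proposition. $\square$

#### Proof of Theorem 2.1

Take a symmetric array of size $n$, and let $(\lambda_\alpha,v_\alpha)$ be the eigenpairs of $H$. The matrix $H$ commutes with the reversal $\mathcal J:e_t\mapsto e_{n-1-t}$. Let $\Pi_\pm=(I\pm\mathcal J)/2$ on the range of $P$. Each $v_\alpha$ lies in the range of $\Pi_+$ or of $\Pi_-$.

Fix $j$ with $n/2<j<3n/2$, fix a sign, and put $b=\Pi_\pm p_j$. Summing a geometric series shows that $\|b\|^2=1/8+O(1/n)$. The vector $p_{-j}$ is a unimodular multiple of $\mathcal Jp_j$. Hence, on the range of $\Pi_\pm$, the matrix $H$ depends on $d_j$ only through the term $2d_j\,bb^*$.

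Apply Lemma S.A.2 with $t=2d_j$, conditionally on the other variables. We obtain
$$\mathbb E\sum_{\alpha:\,\Pi_\pm v_\alpha=v_\alpha}|p_j^*v_\alpha|^2\,\mathbf 1\Big\{|v_\alpha(0)|\ge\frac{n^{3\kappa/2}}{\sqrt N}\,|p_j^*v_\alpha|\Big\}\ \ge\ |\Lambda|\,\mathbb E\Big[\varrho(\tau(\lambda))\,\mathbf 1\Big\{|e_0^*\psi(\lambda)|\ge\frac{n^{3\kappa/2}}{\sqrt N}\Big\}\Big],\tag{S.13}$$
where $\varrho$ is the $\mathscr N(0,4)$ density. By (S.1) and Lemma S.A.1, both $h=b^*(\lambda-H)^{-1}b$ and $1/h$ are $O_{\mathbb P}(1)$. Therefore $\tau(\lambda)=2d_j+1/h$ is $O_{\mathbb P}(1)$ as well.

Let $x$ be an even integer in the range of Proposition 5.1. Since $p_j=\Pi_+p_j+\Pi_-p_j$, there are $j\in\{x,x+2\}$ and a sign for which
$$|e_0^*(\lambda-H)^{-1}b|\ge\tfrac12n^{2\kappa}N^{-1/2}$$
with probability bounded away from zero. For this choice, the right-hand side of (S.13) is at least a positive constant. There are at least $n/3$ such $x$, and each $j$ is selected at most twice. Summing gives
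$$\mathbb E\sum_\alpha\sum_{j\ \mathrm{even}}|p_j^*v_\alpha|^2\,\mathbf 1\big\{|p_j^*v_\alpha|^2\le n^{-3\kappa}Nv_\alpha(0)^2\big\}\ge cn .$$

Because $\sum_\alpha v_\alpha(0)^2=1$, at most $4n^{1-\kappa}$ eigenvectors have $Nv_\alpha(0)^2>n^\kappa$. Each of them contributes at most one to the sum. For the other eigenvectors, the indicator forces
$$I_\alpha(j/2)=2|p_j^*v_\alpha|^2\le2n^{-2\kappa}\le n^{-\kappa}.$$
This proves (2.1).

Let $\pi_\alpha\in[0,1]$ denote the inner sum in (2.1). The fraction of indices $\alpha$ with $\pi_\alpha\ge c_*/2$ has mean at least $c_*/2$. It is therefore at least $c_*/4$ with probability at least $c_*/4$. For each such $\alpha$, a set of at most $n^{\kappa/2}$ frequencies misses mass at least $c_*/2-n^{-\kappa/2}$, which exceeds $c_*/4$ for large $n$. $\square$
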